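\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ball}{\mathrm{ball}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\title{Tight bounds on tree covers of doubling graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A family of trees covers a metric space with stretch $\alpha$ if no tree
shortens a distance and every distance is reproduced, up to the factor
$\alpha$, in one of the trees. For a graph one may ask in addition that the
trees be spanning trees. We determine how many trees are needed for constant
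stretch when the doubling dimension is bounded. We prove the following.
\begin{itemize}
\item[-] For every $d\ge1$, the $d$-dimensional toroidal grids cannot be
  covered with constant stretch by $d$ trees, even if the trees may use new
  vertices and edges.
\item[-] Every weighted graph of doubling dimension at most $D$ is covered by
  $\lfloor D\rfloor+1$ spanning trees, with stretch depending only on $D$.
\item[-] More generally, $d+1$ spanning trees suffice for doubling graphs of
  Assouad--Nagata dimension $d$.
\item[-] The last statement fails without doubling: two spanning trees do not
  suffice for planar graphs of treewidth three.
\end{itemize}
Thus, in doubling dimension $D$, the optimal number of trees is exactly
$\lfloor D\rfloor+1$, whether or not they have to be spanning. This answers the
question of Le, Pham, Than and Tran for doubling metrics.
\end{abstract}

\section{Introduction}

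Let $X$ be a finite metric space. A weighted tree $T$ whose vertex set contains
$X$ is \emph{dominating} if $\dist_T(u,v)\ge\dist_X(u,v)$ for all $u,v\in X$. It
\emph{serves} the pair $u,v$ with stretch $\alpha$ if
$\dist_T(u,v)\le\alpha\cdot\dist_X(u,v)$. A \emph{tree cover of stretch
$\alpha$} is a family of dominating trees that together serve all pairs. If $X$
is the metric of a weighted graph $G$ and all the trees are spanning trees of
$G$, we speak of a \emph{spanning tree cover}, also known as a system of
\emph{collective multiplicative tree spanners}.

Tree covers reduce routing, labeling and distance queries to the same tasks on
trees, at a cost proportional to the number of trees \cite{BFN,DYL,GKR}.
Spanning trees are needed when a message has to follow actual edges, or when a
path has to be reported \cite{CCLST}. Le, Pham, Than and Tran
\cite[Question~1.1]{LPTT} asked for the minimum number of trees that gives
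constant stretch for Euclidean metrics, for doubling metrics and for minor-free
graphs.

Two of these three cases have been resolved. Le et al.\ \cite{LPTT} proved that
Assouad--Nagata dimension $d$ yields a cover by $d+1$ trees. By a theorem of Liu
\cite{Liu}, this gives three trees for minor-free graphs and two for graphs of
bounded treewidth. Three is optimal, since two trees do not suffice for the
two-dimensional toroidal grid \cite{CTX1}. For finite subsets of $\R^d$ the
answer is $d$. This was shown independently by Chen, Tan and Xu \cite{CTX2}, by
Chervonenkis and Kupavskii \cite{CK}, and by Wang (see the account in
\cite{CTX2}).

For doubling dimension $D$, Bartal, Fandina and Neiman \cite{BFN} used
$O(D\log D)$ trees. Chen, Tan and Xu \cite[Corollary~2]{CTX2} showed that, for
integer $D$, the answer is $D$ or $D+1$. Their lower bound is the Euclidean one
and so cannot exceed $D$. Cycles and two-dimensional tori decide the cases $D=1$
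and $D=2$.

The gap for spanning trees is much wider. Chang, Conroy, Le, Solomon and Than
\cite{CCLST} constructed the first spanning tree covers of constant size for
doubling graphs. They obtain stretch $1+\eps$ with $\eps^{-\tilde O(D)}$ trees,
that is, $2^{\tilde O(D)}$ trees for constant stretch.

\subsection{Results of this paper}

We close both gaps; see Table~\ref{tab}.

In Section~\ref{sec:dim} we prove a ``dimension'' lemma. It concerns families of
trees that serve only the pairs between two prescribed sets, and it bounds the
dimension of the region where both sets are dense. In Section~\ref{sec:torus} we
use it to show that the $d$-dimensional toroidal grids need $d+1$ trees
(Theorem~\ref{thm:torus}). This is one more than $\R^d$ needs, although the two
spaces are locally isometric. The $d$-torus embeds in $\R^{d+1}$ with bounded
distortion, so the theorem also implies the lower bound of \cite{CTX2,CK} on the
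number of trees in Euclidean space. Our proof uses compactness. Unlike the one
in \cite{CTX2}, it gives no rate of growth for the stretch.

In Section~\ref{sec:upper} we match the lower bound with spanning trees
(Theorem~\ref{thm:upper} and Corollary~\ref{cor:main}). In
Section~\ref{sec:tw} we show that the doubling hypothesis of
Theorem~\ref{thm:upper} is needed. In particular, the two-tree cover of
\cite{LPTT} for bounded treewidth cannot be made spanning
(Theorem~\ref{thm:tw}).

\begin{table}[ht]
\centering\small
\begin{tabular}{lccc}
\hline\hline
Class & Kind of trees & Earlier bounds & This paper\\
\hline\hline
Doubling dimension $D$ & dominating & $D$ or $D+1$ \cite{CTX2} & $D+1$\\
\quad($D$ an integer) & spanning & $\le 2^{\tilde O(D)}$ \cite{CCLST} & $D+1$\\
\hline
Toroidal grids & dominating & $d$ or $d+1$ \cite{CTX2} & $d+1$\\
\quad of dimension $d$ & spanning & $\le 2^{\tilde O(d)}$ \cite{CCLST} & $d+1$\\
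\hline
Doubling and minor-free & spanning & $\ge3$ \cite{CTX1} & $3$\\
\hline
Planar, treewidth $3$ & dominating & $2$ \cite{LPTT} & \\
 & spanning & $\ge 2$ & $\ge3$\\
\hline\hline
\end{tabular}
\caption{Number of trees needed for constant stretch.}\label{tab}
\end{table}

\subsection{Notation and definitions}

Graphs are finite and connected, with positive edge lengths, and $\alpha\ge1$
throughout. We write $\ball(x,r)$ for a closed ball and $|x|$ for the maximum
norm of $x\in\R^d$. An \emph{$r$-chain} is a sequence of points in which
consecutive points are at distance at most $r$. The \emph{$r$-components} of a
coloring are the maximal sets that are connected by monochromatic $r$-chains. A
set is \emph{$r$-separated} if its points are at pairwise distance more than
$r$. An \emph{$r$-net} is a maximal $r$-separated set.

As in \cite{CTX2}, a finite metric space or graph has \emph{doubling dimension
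at most $D$} if it is isometric to a subset of a metric space in which every
ball can be covered by at most $2^D$ balls of half the radius. Repeated halving
shows that
\begin{equation}\label{pack}
\text{a ball of radius $R\ge r$ has at most $(4R/r)^D$ points of an
$r$-separated set.}
\end{equation}
A space has \emph{Assouad--Nagata dimension at most $d$ with constant $c\ge1$}
if for every $r>0$ it has a coloring with $d+1$ colors whose $r$-components have
diameter at most $cr$.

The \emph{toroidal grid} $X_N^d$ is the graph on $(\Z/N\Z)^d$ in which two
vertices are adjacent if they differ by at most one in every coordinate. It is
isometric to a subset of $(\R/N\Z)^d$ with the maximum metric. There a ball is a
product of $d$ arcs, so $X_N^d$ has doubling dimension at most $d$. Omitting the
diagonal edges changes distances by a factor of at most $d$.

A \emph{tree pseudometric} on a set $\Omega$ is a pseudometric $t$ with values
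in $[0,\infty]$ that satisfies the four-point condition
\[
t(u,w)+t(v,z)\le\max\{t(u,v)+t(w,z),\ t(u,z)+t(v,w)\}.
\]
Distances in a weighted tree satisfy this condition, and it is preserved under
limits.

We write $\dim$ for topological dimension, with $\dim\emptyset=-1$. A
\emph{separator} between disjoint closed sets $P,Q$ of a space $Z$ is a closed
set whose complement is a disjoint union of two open sets, one containing $P$
and the other containing $Q$. We use the following classical results. In
(D1)--(D4) all sets lie in $\R^d$ and $Z$ is compact; for proofs see \cite{Eng}.
\begin{itemize}
\item[(D1)] A subset of a countable union of closed sets of dimension at most
  $m$ has dimension at most $m$.
\item[(D2)] If $C\subseteq Z$ and $\dim C\le m$, where $m\ge0$, then any two
  disjoint closed subsets of $Z$ have a separator $S$ with
  $\dim(S\cap C)\le m-1$.
\item[(D3)] (Eilenberg and Otto) If any $m+1$ pairs of disjoint closed subsets
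  of $Z$ have separators with empty intersection, then $\dim Z\le m$.
\item[(D4)] (Ostrand) If $\dim Z\le m$ and $\eps>0$, then $Z$ is covered by
  $m+1$ finite families, each consisting of pairwise disjoint compact sets of
  diameter at most $\eps$.
\item[(Hex)] (Gale \cite{Gale}) If $\{0,\dots,n\}^d$ is colored with
  $1,\dots,d$, then for some $j$ there is a $1$-chain of color $j$ from the face
  $x_j=0$ to the face $x_j=n$.
\end{itemize}

\section{The ``Dimension'' Lemma for Two-Sided Covers}\label{sec:dim}

Chervonenkis and Kupavskii \cite{CK} showed that a finite-dimensional compact
space whose finite subsets are covered by $m$ trees with bounded stretch has
dimension at most $m$. Chen, Tan and Xu \cite{CTX2} proved a quantitative
counterpart by removing the trees one at a time. We also remove one tree at a
time. After a removal we only know that the pairs on opposite sides of a cut are
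served, and so we need a bound for the following weaker kind of cover.

\begin{definition}
A \emph{two-sided $m$-cover} of stretch $\alpha$ consists of a set
$\Omega=A\cup B$, a bounded map $p:\Omega\to\R^d$, and tree pseudometrics
$t_1,\dots,t_m$ on $\Omega$ such that
\begin{enumerate}
\item $t_j(u,v)\ge|p(u)-p(v)|$ for all $j$ and all $u,v\in\Omega$;
\item for all $a\in A$ and $b\in B$ there is a $j$ with
  $t_j(a,b)\le\alpha|p(a)-p(b)|$.
\end{enumerate}
Its \emph{core} is the compact set $\overline{p(A)}\cap\overline{p(B)}$.
\end{definition}

The only property of trees that we use is that they do not wind around a circle.

\begin{fact}\label{lift}
Let $t$ be a tree pseudometric on $\Omega$, let $s>0$, and let
$\theta:\Omega\to\R/\Z$. Suppose that $\theta(u)$ and $\theta(v)$ are at
distance at most $1/4$ whenever $t(u,v)\le s$. Then there is a function
$g:\Omega\to\R$ with $g\equiv\theta\pmod 1$ such that $|g(u)-g(v)|\le1/4$
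whenever $t(u,v)\le s$.
\end{fact}

\begin{proof}
Join $u$ and $v$ if $t(u,v)\le s$, and let $\varphi(u,v)\in[-1/4,1/4]$ represent
$\theta(v)-\theta(u)$. It suffices to show that $\varphi$ sums to zero along
every closed walk. For a walk of length at most three the sum is an integer of
absolute value at most $3/4$, hence zero.

In a longer closed walk fix a point $z$, let $v$ be a point of the walk farthest
from $z$, and let $u,w$ be its neighbors on the walk. The four-point condition
gives $t(u,w)+t(v,z)\le s+t(v,z)$, and $t(v,z)$ is finite. So $u$ and $w$ are
joined. Skipping $v$ shortens the walk and does not change the sum.
\end{proof}

\begin{lemma}[The ``dimension'' lemma]\label{dim}
The core $Z$ of a two-sided $m$-cover has dimension at most $m$.
\end{lemma}

\begin{proof}
We use induction on $m$. If $m=0$, then $A$ or $B$ is empty, and so is $Z$. Let
$m\ge1$. The main step is the following claim.

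\begin{claim}\label{cut}
Let $K\subseteq Z$ be closed and let $\theta:K\to\R/\Z$ be continuous. Then there
is a set $C\subseteq K$ with $\dim C\le m-1$ such that $\theta$ has a continuous
lift $K\setminus C\to\R$.
\end{claim}

\begin{proof}
Extend $\theta$ continuously to a compact neighborhood $K^+$ of $K$ in $\R^d$.
Choose $s>0$ so that points of $K^+$ at distance at most $s$ have values at
distance at most $1/4$. Apply Fact~\ref{lift} to $t_m$ and $\theta\circ p$ on
$p^{-1}(K^+)$, and let $g$ be the resulting function.

Cover $K$ by finitely many open balls $U\subseteq K^+$ of diameter at most
$s/\alpha$. On such a ball, $\theta$ has a continuous lift $\theta_U$ whose
values differ by at most $1/4$. Give each $u\in p^{-1}(U)$ the integer
\emph{label} $g(u)-\theta_U(p(u))$. If two such elements satisfy
$t_m(u,v)\le s$, their labels differ by at most $1/2$ and are therefore equal.

For $I\subseteq\Z$, consider the elements of $A\cap p^{-1}(U)$ with label in $I$
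and the elements of $B\cap p^{-1}(U)$ with label outside $I$. Every pair $a,b$
of this kind has $t_m(a,b)>s\ge\alpha|p(a)-p(b)|$. Hence these two sets, with
$t_1,\dots,t_{m-1}$, form a two-sided $(m-1)$-cover. By induction its core $Z_I$
has dimension at most $m-1$.

Let $C$ be the set of points $y\in K$ such that the label is not constant on the
preimage of any neighborhood of $y$. This does not depend on the ball $U\ni y$.
Near a point of $K\setminus C$, the function $g$ equals $\theta_U\circ p$ plus a
constant. So the limit of $g(u)$ as $p(u)\to y$ defines a continuous lift of
$\theta$ on $K\setminus C$. By (D1), it remains to cover $C\cap U$ by countably
many of the sets $Z_I$.

Let $y\in C\cap U$. Both $p(A)$ and $p(B)$ meet every neighborhood of $y$. Hence
there are $a_n\in A$ and $b_n\in B$ with different labels such that
$p(a_n)\to y$ and $p(b_n)\to y$. If only finitely many labels occur on $A$ near
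$y$, then a subsequence of the $a_n$ has a constant label $k$, and
$y\in Z_{\{k\}}$. If only finitely many occur on $B$ near $y$, then in the same
way $y\in Z_{\Z\setminus\{k\}}$ for some $k$.

Let $C_\infty$ consist of the remaining points of $C\cap U$. List the open balls
of rational center and radius that lie in $U$ and meet $C_\infty$. Over each of
them, infinitely many labels occur on $A$ and also on $B$. So we can choose over
each ball in turn an element of $A$ and an element of $B$, never using a label
twice. If $I$ is the set of labels of the chosen elements of $A$, then
$C_\infty\subseteq Z_I$.
\end{proof}

We now verify the hypothesis of (D3). Let $(P_0,Q_0),\dots,(P_m,Q_m)$ be pairs of
disjoint closed subsets of $Z$. Choose a continuous map
$f=(f_0,f_1):Z\to[-1,1]^2$ with $f_i=-1$ on $P_i$ and $f_i=1$ on $Q_i$. The
boundary $\Sigma$ of the square $[-1,1]^2$ is a circle. Apply Claim~\ref{cut} to
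$K=\{|f|\ge1/2\}$ and $\theta=f/|f|:K\to\Sigma$, and obtain $C$.

By $m$ applications of (D2), there are a separator $S$ between $\{|f|\le1/2\}$
and $\{|f|=1\}$, and separators $S_i$ between $P_i$ and $Q_i$ for $2\le i\le m$,
whose common intersection misses $C$. Let $Y=S_2\cap\dots\cap S_m$, with $Y=Z$
if $m=1$.

On the closed set $S\cap Y\subseteq K\setminus C$ the map $\theta$ has a real
lift. By Tietze's theorem, this lift extends over the part of $Y$ on the side of
$S$ that contains $\{|f|\le1/2\}$. Project the extension back to $\Sigma$, and
use $\theta$ itself on the other side of $S$. We get a continuous map
$(\Theta_0,\Theta_1):Y\to\Sigma$ that agrees with $f$ where $|f|=1$.

For $i=0,1$, extend $\Theta_i$ to a continuous function on $Z$ that is $-1$ on
$P_i$ and $1$ on $Q_i$. Its zero set $S_i$ is a separator between $P_i$ and
$Q_i$. Since $(0,0)\notin\Sigma$, we have $S_0\cap S_1\cap Y=\emptyset$. Thus
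$\dim Z\le m$.
\end{proof}

We will apply the lemma in the following finite form.

\begin{corollary}\label{finite}
For all $d$, $m$, $\alpha$ and $\eps>0$ there is a $\delta>0$ with the following
property. For every finite two-sided $m$-cover of stretch $\alpha$ such that
$p(\Omega)\subseteq\R^d$ has diameter at most $1$, the points within $\delta$ of
both $p(A)$ and $p(B)$ have a coloring with $m+1$ colors whose
$\delta$-components have diameter at most $\eps$.
\end{corollary}

\begin{proof}
Otherwise there is, for each $n$, a counterexample with $\delta=1/n$. Let its
sides be $A_n,B_n$, and let $Z_n$ be the set that cannot be colored. We may
assume that its positions lie in $[0,1]^d$. Fix a free ultrafilter on the
indices. Put $A=\prod_nA_n$ and $B=\prod_nB_n$, and define $p$ and
$t_1,\dots,t_m$ on $A\cup B$ as limits along the ultrafilter. For each pair
$a,b$, one index $j$ works for almost all $n$. So we obtain a two-sided
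$m$-cover, and its core $Z$ has dimension at most $m$.

Cover $Z$ as in (D4) by sets of diameter at most $\eps/2$. Choose
$0<\gamma\le\eps/4$ so that distinct sets of one family are more than $3\gamma$
apart. The limit of any sequence of points $z_n\in Z_n$ lies in $Z$. Hence, for
almost all $n$, every point of $Z_n$ is within $\gamma$ of $Z$. Fix such an $n$
with $1/n\le\gamma$, and color each point of $Z_n$ by a family that has a set
within $\gamma$ of it. A monochromatic $(1/n)$-chain stays within $\gamma$ of a
single set, so it has diameter at most $\eps$. This is a contradiction.
\end{proof}

Clearly any smaller $\delta$ has the same property.

\section{Lower Bounds on Tree Covers for Toroidal Grids}\label{sec:torus}

\begin{theorem}\label{thm:torus}
For all $d\ge1$ and $\alpha$, and all sufficiently large $N$, the toroidal grid
$X_N^d$ has no tree cover of stretch $\alpha$ with $d$ trees.
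\end{theorem}

We first describe the idea. Unroll the torus. The $j$th tree cannot wind around
the $j$th direction, and so it labels the points in a way that separates two
distant faces of a large box. The tree serves no close pair with different
labels. We would like to restrict attention to the wall between low and high
labels, where one tree fewer is available, and to repeat this $d$ times.

The difficulty is that, after the first step, we only have two sides $A$ and
$B$. The next tree may put its wall for $A$ in one place and its wall for $B$ in
another. The dimension lemma shows that the region where the two sides disagree
is too thin to matter.

\begin{proof}
Suppose that $T_1,\dots,T_d$ form such a cover. Divide all lengths by $N$. Let
$\Gamma=\frac1N\Z^d$, and let $\pi$ be the projection of $\Gamma$ onto the
toroidal grid. For $x,y\in\Gamma$ put $t_j(x,y)=\dist_{T_j}(\pi x,\pi y)$. Then
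$t_j(x,y)\ge|x-y|$ whenever $|x-y|\le1/2$. Moreover, every pair $x,y$ is
\emph{served} by some $t_j$, in the sense that $t_j(x,y)\le\alpha|x-y|$.

Apply Fact~\ref{lift} to $T_j$, with $s=1/4$ and with $\theta$ the $j$th
coordinate modulo $1$. Let $g_j$ be the resulting function on the toroidal grid,
and define the integer labels
\[
h_j(x)=x_j-g_j(\pi x)\qquad(x\in\Gamma).
\]
If $|x-y|\le1/4$ and $t_j(x,y)\le1/4$, then $|h_j(x)-h_j(y)|\le1/2$, so the
labels are equal. With $\rho=1/(4\alpha)$ we conclude that
\begin{equation}\label{dead}
\text{if $|x-y|\le\rho$ and $h_j(x)\ne h_j(y)$, then $t_j$ does not serve $x,y$.}
\end{equation}
Let $W=\max_j\max|g_j|$, so that $|h_j(x)-x_j|\le W$. Fix an integer $M>2W+4$,
and let $Q=\Gamma\cap[0,M]^d$.

A coloring of a subset of $Q$ is \emph{$\delta$-safe} if, for every $j$, no
$\delta$-chain of color $j$ leads from a point with $x_j\le\delta$ to a point
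with $x_j\ge M-\delta$. Two sets $A,B\subseteq\Gamma$ form an \emph{$m$-pair} if
all $a\in A$ and $b\in B$ with $|a-b|\le\rho$ are served by one of
$t_1,\dots,t_m$. Let $Z(A,B,\delta)$ be the set of points of $Q$ within $\delta$
of both $A$ and $B$.

\begin{claim}\label{safe}
For $0\le m\le d$ there is a number $\delta_m\in(0,\rho/2]$, depending only on
$m$, $d$ and $\alpha$, such that for every $m$-pair $(A,B)$ the set
$Z(A,B,\delta_m)$ has a $\delta_m$-safe coloring with the colors $1,\dots,m$.
\end{claim}

\begin{proof}
For $m=0$ take $\delta_0=\rho/2$; the set is then empty. Let $m\ge1$ and put
$\eta=\delta_{m-1}/2$. Define $\eps_0=\eta$. For $1\le k\le2^d$, let
$\eps_k\le\eps_{k-1}/4$ be a value of $\delta$ given by Corollary~\ref{finite}
for $m-1$ trees and $\eps=\eps_{k-1}/2$. Put $\delta_m=\eps_{2^d}$. Let $(A,B)$
be an $m$-pair.

\medskip\noindent
\textbf{Step 1:} \emph{The points where the two sides agree.}
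Call $z\in Q$ \emph{agreeing} if there are $a\in A$ and $b\in B$, both within
$\eta$ of $z$, with $h_m(a)=h_m(b)$. Fix one such common label $\sigma(z)$. Put
\[
A'=\{a\in A: h_m(a)\le M/2\},\qquad B'=\{b\in B:h_m(b)>M/2\}.
\]
By (\ref{dead}), $(A',B')$ is an $(m-1)$-pair. By induction, $Z'=Z(A',B',2\eta)$
has an $\eta$-safe coloring with $1,\dots,m-1$. Give the color $m$ to all
agreeing points outside $Z'$.

The resulting coloring is $\eta$-safe. Indeed, suppose that an $\eta$-chain of
color $m$ leads from $x_m\le\eta$ to $x_m\ge M-\eta$. Then
$\sigma\le2\eta+W\le M/2$ at its first point, and $\sigma\ge M-2\eta-W>M/2$ at
its last point. So it has consecutive points $z,z'$ with
$\sigma(z)\le M/2<\sigma(z')$. Now $z$ is within $\eta$ of $A'$ and within
$2\eta$ of $B'$. Thus $z\in Z'$, a contradiction.

\medskip\noindent
\textbf{Step 2:} \emph{The remaining points.}
Let $Z^*$ be the set of points of $Z(A,B,\delta_m)$ that are still uncolored.
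None of them is agreeing. Tile $\R^d$ by half-open cubes of side $\eta/2$. Split
the cubes into $2^d$ groups so that cubes of one group are at least $\eta/2$
apart. In round $k=1,\dots,2^d$ we color the points of $Z^*$ in the $k$th group,
and we show that the coloring is $\eps_k$-safe afterwards.

Consider a cube $H$ of the $k$th group that contains a point $z\in Z^*$. Let
$A_H=A\cap\ball(z,\eta)$ and $B_H=B\cap\ball(z,\eta)$. These sets have no label
$h_m$ in common, and their union has diameter at most $2\eta\le\rho$. By
(\ref{dead}), they form a two-sided $(m-1)$-cover with $t_1,\dots,t_{m-1}$ and
with $p$ the inclusion. Since $\delta_m\le\eta/4$, every point of $Z^*\cap H$ is
within $\delta_m\le\eps_k$ of both $A_H$ and $B_H$. By Corollary~\ref{finite} we
can color $Z^*\cap H$ with $1,\dots,m$ so that the $\eps_k$-components have
diameter at most $\eps_{k-1}/2$. Do this in all cubes of the group. As
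$\eps_k<\eta/2$, the same diameter bound holds for the whole set of newly colored
points.

Suppose that an $\eps_k$-chain of color $j$ now leads from $x_j\le\eps_k$ to
$x_j\ge M-\eps_k$. Delete its newly colored points. Each deleted run has
diameter at most $\eps_{k-1}/2$, so some points remain. Because
$2\eps_k+\eps_{k-1}/2\le\eps_{k-1}$, they form an $\eps_{k-1}$-chain of color $j$
from $x_j\le\eps_{k-1}$ to $x_j\ge M-\eps_{k-1}$. This contradicts the safety of
the coloring before round $k$.

After the last round, all of $Z(A,B,\delta_m)$ is colored, and the coloring is
$\delta_m$-safe.
\end{proof}

Finally, $(\Gamma,\Gamma)$ is a $d$-pair and $Z(\Gamma,\Gamma,\delta_d)=Q$. If
$N\ge1/\delta_d$, then a $\delta_d$-safe coloring of $Q$ with $d$ colors
contradicts (Hex).
\end{proof}

\section{Spanning Tree Covers for Doubling Graphs}\label{sec:upper}

\begin{theorem}\label{thm:upper}
Let $G$ be a weighted graph of doubling dimension at most $D$, and of
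Assouad--Nagata dimension at most $d$ with constant $c$. Then $G$ has a spanning
tree cover with $d+1$ trees whose stretch depends only on $D$ and $c$.
\end{theorem}

Each color gives one hierarchy of partitions, as in \cite{LPTT}, and each
hierarchy gives one tree. From Chang et al.\ \cite{CCLST} we take the plan of
using parts of small diameter in their own induced subgraphs, and of running one
shortest path through each part. The point here is to do this without adding any
hierarchies.

\subsection{The partitions}

Scale $G$ so that all distances between distinct vertices exceed $1$. Put
\[
\mu=(24c)^D,\qquad \kappa=6\mu+6\cdot20^D+2,
\]
and choose a power of two $R=2^K$ such that
\begin{equation}\label{R}
R\ge3\kappa^2(16+4\kappa)^D\quad\text{and}\quad R\ge2(\log_2\nu+2),
\quad\text{where }\nu=(4\kappa R)^D.
\end{equation}
Let $r_i=R^i$, and let $Y_i$ be an $r_i$-net of $G$; thus $Y_0=V(G)$. Color $Y_i$
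with $d+1$ colors so that the $6r_i$-components have diameter at most $6cr_i$. By
(\ref{pack}), each of them has at most $\mu$ points.

\begin{lemma}\label{hier}
For each color $j$ there are partitions $\mathcal P_0,\mathcal P_1,\dots$ of
$V(G)$, where $\mathcal P_0$ consists of singletons and each partition refines
the next, with the following properties.
\begin{itemize}
\item[(a)] Every part of $\mathcal P_i$ induces a connected subgraph of diameter
  at most $\kappa r_i$.
\item[(b)] Every part of $\mathcal P_i$ contains a point of $Y_i$.
\item[(c)] If $i\ge1$ and $x\in Y_i$ has color $j$, then $\ball(x,2r_i)$ lies in
  one part of $\mathcal P_i$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $\mathcal P_{i-1}$ has been constructed, and call its parts
\emph{cells}. They have diameter at most $\Delta=\kappa r_{i-1}\le r_i$.

For each $x\in Y_i$ of color $j$, take the union of the cells that meet
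$\ball(x,2r_i)$. It induces a subgraph of radius at most $3r_i$ around $x$. Merge
such unions as long as two of them intersect, and call the resulting sets
\emph{seeds}. The points $x$ of one seed lie in one $6r_i$-component, so a seed
induces a subgraph of diameter at most $6\mu r_i$. Every cell that meets $Y_i$
and is not contained in a seed becomes a seed by itself.

We grow the seeds into the parts of $\mathcal P_i$; this ensures (b) and (c). A
vertex is \emph{claimed} if it belongs to one of the growing sets. Its
\emph{depth} is its distance from the seed within that set. To \emph{process} a
vertex $v$, take a shortest path from $v$ to the set of claimed vertices, ending
at $w$, say. Add all unclaimed cells that meet this path to the set of $w$. The
new vertices have depth at most the depth of $w$, plus the length of the path,
plus $\Delta$.

For $0\le k\le K$ let $\rho_k=r_i/2^k$, and let $S_k$ be a $\rho_k$-net, with
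$S_0=Y_i$ and $S_K=Y_{i-1}$. In round $k=1,\dots,K$ we process all of $S_k$.
Since $S_{k-1}$ is already claimed, each path in this round has length at most
$2\rho_k$. By (\ref{pack}) and greedy coloring, $S_k$ splits into at most
$(16+4\Delta/\rho_k)^D$ classes that are $(4\rho_k+\Delta)$-separated. We process
one class after another. No path ends in a cell that was claimed for another
vertex of the same class. Hence each class raises the maximum depth by at most
$2\rho_k+\Delta$.

The rounds with $\rho_k\ge\Delta$ raise the maximum depth by at most
$\sum_k20^D\cdot3\rho_k\le3\cdot20^Dr_i$ in total. There are at most $\kappa$
other rounds. As $\rho_k\ge r_{i-1}$, each of them contributes at most
$(16+4\kappa)^D\cdot3\kappa r_{i-1}$, and by (\ref{R}) they contribute at most
$r_i$ together.

Every cell meets $S_K$, so in the end all cells are claimed. Each resulting set
induces a subgraph of diameter at most $6\mu r_i+2(3\cdot20^D+1)r_i=\kappa r_i$.
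\end{proof}

By (b), $\mathcal P_i=\{V(G)\}$ for large $i$. The \emph{children} of a part of
$\mathcal P_i$ are the parts of $\mathcal P_{i-1}$ contained in it. By (a), (b)
and (\ref{pack}), a part has at most $\nu$ children.

\subsection{The trees}

\begin{lemma}\label{tree}
Given partitions as in Lemma~\ref{hier}, there is a spanning tree $T$ of $G$ in
which any two vertices of a part of $\mathcal P_i$ are at distance at most
$9\kappa\nu r_i$.
\end{lemma}

\begin{proof}
For a part $C\in\mathcal P_i$ and a nonempty set $X\subseteq C$ of \emph{roots},
we define recursively a spanning forest $F(C,X)$ of $G[C]$ with exactly one root
in each component. For $i=0$ it has no edges.

Let $i\ge1$. Form a graph on the children of $C$, using the edges of $G[C]$ of
length at most $\kappa r_i$. It is connected by (a). Call a child \emph{rooted}
if it meets $X$, and take a spanning forest $\Phi$ of this graph with exactly one
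rooted child in each component. Every unrooted node of $\Phi$ that is not a leaf
selects a successor with the largest number of descendants, and the edge to this
successor is called \emph{heavy}. The route from any node to its rooted ancestor
uses at most $\log_2\nu+1$ edges that are not heavy. Indeed, along each of them,
except possibly the last, the number of descendants at least doubles.

For a rooted child $C'$, put $X'=X\cap C'$. For an unrooted child $C'$, let
$u\in C'$ be the end of the edge of $\Phi$ towards the root. Let $v\in C'$ be the
end of the heavy edge leading away from the root, or $v=u$ if there is none. Take
a shortest $u$--$v$ path in $G[C']$, call it a \emph{highway}, and let $X'$ be
its vertex set. Now $F(C,X)$ consists of the edges of $\Phi$, these highways, and
the forests $F(C',X')$. Every unrooted child is spanned by a tree and is attached
by one edge, so $F(C,X)$ is a forest of the required kind.

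Put $\gamma=4\kappa\nu$. We show by induction that every vertex is within
$\gamma r_i$ of its root in $F(C,X)$. The path to the root follows $\Phi$. Each
edge of $\Phi$ and each highway on the way contributes at most $\kappa r_i$. The
path uses one of the forests $F(C',X')$ only at its start, and after an edge of
$\Phi$ that is not heavy. By (\ref{R}), its length is at most
\[
2\nu\kappa r_i+(\log_2\nu+2)\,\gamma r_{i-1}\le\gamma r_i .
\]

Let $T=F(V(G),\{x\})$ for an arbitrary vertex $x$. Every part $C\in\mathcal P_i$
occurs in the recursion. Its root set is either $\{x\}$, or the intersection of
$C$ with a highway. That highway is contained in $T$, and it is a shortest path
in $G[C^*]$ for some part $C^*\supseteq C$. So by (a) any two roots of $C$ are
within $\kappa r_i$ in $T$. Hence any two vertices of $C$ are within
$(2\gamma+\kappa)r_i\le9\kappa\nu r_i$ in $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
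Let $T_j$ be the tree that Lemmas~\ref{hier} and~\ref{tree} give for the color
$j$. For distinct vertices $u,v$, choose $i\ge1$ with
$r_{i-1}<\dist_G(u,v)\le r_i$. Let $x\in Y_i$ be within $r_i$ of $u$, and let $j$
be its color. Both $u$ and $v$ lie in $\ball(x,2r_i)$. Therefore
$\dist_{T_j}(u,v)\le9\kappa\nu R\cdot\dist_G(u,v)$.
\end{proof}

\subsection{The exact number of trees}

The next fact is a uniform version of a theorem of Le Donne and Rajala \cite{LR}.
We include a proof for completeness.

\begin{fact}\label{nagata}
A finite metric space of doubling dimension at most $D$ has Assouad--Nagata
dimension at most $\lfloor D\rfloor$, with a constant depending only on $D$.
\end{fact}

\begin{proof}
Fix $r$ and a large multiple $q$ of $3$. Let $Y$ be a subset of an $r$-net with
at most $\Lambda$ points in every ball of radius $2qr$. For each point $x$ of a
$qr$-net of $Y$, cut the range of distances $(qr,2qr]$ from $x$ into $q/3$ shells
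of width $3r$, and select a shell with at most $3\Lambda/q$ points of $Y$. Let
$Y'$ be the set of points of $Y$ in the selected shells.

A $3r$-chain in $Y\setminus Y'$ starts inside one of these shells and cannot
cross it, so it has diameter at most $4qr$. By (\ref{pack}), a ball of radius
$2qr$ contains at most $16^D\cdot3\Lambda/q$ points of $Y'$. Give $Y\setminus Y'$
a new color and continue with $Y'$.

Start with the whole $r$-net, for which $\Lambda=(8q)^D$. After
$\lfloor D\rfloor+1>D$ steps the bound $\Lambda$ is less than $1$, if $q$ is
large in terms of $D$. So the net is completely colored. Give every other point
the color of a net point within $r$ of it. The $r$-components then have diameter
at most $(4q+2)r$.
\end{proof}

\begin{corollary}\label{cor:main}
Let $D\ge1$. The least number of trees that covers every finite metric space of
doubling dimension at most $D$, with stretch depending only on $D$, is
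$\lfloor D\rfloor+1$. The same holds for spanning tree covers of weighted graphs
of doubling dimension at most $D$.
\end{corollary}

\begin{proof}
The upper bound follows from Theorem~\ref{thm:upper} and Fact~\ref{nagata}, since
a finite metric space can be viewed as a complete weighted graph. The lower bound
is Theorem~\ref{thm:torus} with $d=\lfloor D\rfloor$.
\end{proof}

Liu \cite{Liu} proved that weighted graphs excluding a fixed minor have
Assouad--Nagata dimension at most $2$, and that those of bounded treewidth have
Assouad--Nagata dimension at most $1$. The constants depend only on the minor and
on the treewidth, respectively. Theorem~\ref{thm:upper} therefore also gives the
following.

\begin{corollary}
Graphs of bounded doubling dimension are covered with constant stretch by three
spanning trees if they exclude a fixed minor, and by two spanning trees if they
have bounded treewidth.
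\end{corollary}

Two-dimensional toroidal grids without diagonals, and cycles, show that these
numbers cannot be lowered in general.

\section{Lower Bounds for Planar Graphs of Treewidth Three}\label{sec:tw}

Graphs of bounded treewidth have Assouad--Nagata dimension at most $1$. So the
next theorem shows that doubling cannot be dropped from Theorem~\ref{thm:upper}.
Its proof follows a nested sequence of edges whose ends get farther and farther
apart in one tree. This is the argument by which Corneil, Dragan, K\"ohler and
Xiang \cite{CDKX} show that $2$-trees have no additive tree spanner of bounded
surplus. We close the sequence into a cycle that the second tree is unable to
cut.

\begin{theorem}\label{thm:tw}
For every integer $\alpha\ge1$ there is an unweighted planar graph of treewidth
at most $3$, with $2^{O(\alpha^5)}$ vertices, that has no spanning tree cover of
stretch $\alpha$ with two trees.
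\end{theorem}

We use the following observation.

\begin{fact}\label{two}
Suppose that two trees cover $G$ with stretch $\alpha$, and that $S$ has diameter
at most $r$ in $G$. If $S$ has diameter more than $2\alpha r$ in one tree, then
it has diameter at most $3\alpha r$ in the other.
\end{fact}

\begin{proof}
Let $u,v\in S$ be more than $2\alpha r$ apart in the first tree. In that tree,
every point of $S$ is more than $\alpha r$ away from $u$ or from $v$. So in the
second tree it is within $\alpha r$ of $u$ or of $v$. The second tree also serves
the pair $u,v$.
\end{proof}

\paragraph{Definition of the graph.}
Put $\Delta=5\alpha$, $s=25\alpha^2$ and $L=12\alpha s+\Delta+1$. Start with an
edge $x_0y_0$ of generation $0$. On every edge of generation $g<(2L+1)s$, build a
new vertex adjacent to both of its ends; the two new edges have generation $g+1$.
The resulting graph $F$ is outerplanar, and its edges have length $1$. For an
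edge $e$, let $F(e)$ consist of $e$ and everything built on it. It meets the rest
of $F$ only in the ends of $e$. The \emph{level} of a vertex is its distance from
$x_0$ in $F$.

To obtain $G$, add a vertex $o$ and join it, by edges of length $s$, to $x_0$ and
to all vertices of level $L$. Then $G$ is planar and has treewidth at most $3$.
Subdividing the long edges gives an unweighted graph with the same two
properties. A spanning tree of the subdivision induces a spanning tree of $G$
with the same distances, so it is enough to treat $G$.

\begin{proof}[Proof of Theorem~\ref{thm:tw}]
Suppose that two spanning trees cover $G$ with stretch $\alpha$. The vertices
whose level is at most $\Delta$ or equal to $L$ form a set of diameter at most
$4s$ in $G$. By Fact~\ref{two}, this set has diameter at most $12\alpha s$ in one
of the trees. Call that tree \emph{red} and the other one \emph{blue}. An edge
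$e$ of $F$ is \emph{broken} if no blue path inside $F(e)$ joins its ends.

We define edges $e_k=x_ky_k$ for $0\le k\le2L$, starting from $x_0y_0$. In step
$k$, let $z_0=y_k$, and for $1\le i\le s$ let $z_i$ be the vertex built on the
edge $x_kz_{i-1}$.
\begin{itemize}
\item If some edge $z_{i-1}z_i$ is broken, take the least such $i$ and put
  $(x_{k+1},y_{k+1})=(z_{i-1},z_i)$. This is a \emph{regular step}.
\item Otherwise put $(x_{k+1},y_{k+1})=(z_0,z_1)$. This is a \emph{fan step}. The
  blue paths inside the graphs $F(z_{i-1}z_i)$ then concatenate to a path, so the
  blue distance between $z_0$ and $z_s$ is at least $s$.
\end{itemize}
The sequence $x_0,x_1,\dots$ is a walk in $F$. The graph $F(e_{k+2})$ is
contained in $F(e_k)$ and avoids both ends of $e_k$. Hence every path in $F$ from
$x_0$ to $x_{2L}$ meets the disjoint edges $e_0,e_2,\dots,e_{2L}$. It follows
that some $x_b$ has level exactly $L$; clearly $b>\Delta$.

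Let $\beta_k$ be the blue distance between $x_k$ and $y_k$.

\begin{claim}\label{grow}
If $e_k$ is broken and step $k$ is regular, then
$\beta_{k+1}\ge\min\{\beta_k+1,\,2s\}$.
\end{claim}

\begin{proof}
Let $e_{k+1}=z_{i-1}z_i$, and let $P$ be the blue path from $z_{i-1}$ to $z_i$.
If $P$ contains $o$, its length is at least $2s$. Otherwise $P$ lies in $F$. As
$e_{k+1}$ is broken, $P$ uses no edge of $F(e_{k+1})$, and therefore it passes
through $x_k$.

By the choice of $i$, the vertex $z_{i-1}$ is joined to $y_k$ by a blue path
inside $F(e_k)$. Since $e_k$ is broken, the part of $P$ from $z_{i-1}$ to $x_k$
cannot stay inside $F(e_k)$. It must leave through $y_k$, so it contains the blue
path from $y_k$ to $x_k$. At least one more edge is needed to reach $z_i$.
\end{proof}

Now let $\Delta\le k<b$. We show that the red path between $x_k$ and $x_{k+1}$
has length less than $2s$.

\textbf{Case 1:} \emph{The steps $k-\Delta,\dots,k-1$ are all regular.}
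A regular step produces a broken edge, so Claim~\ref{grow} gives
$\beta_k\ge\Delta>4\alpha$. Apply Fact~\ref{two} to $\{x_k,y_k,x_{k+1}\}$ with
$r=2$. The red distance is at most $6\alpha<2s$.

\textbf{Case 2:} \emph{One of these steps is a fan step.}
The vertices $z_0,z_s$ of that step, together with $x_k$ and $x_{k+1}$, form a
set of diameter at most $r=2\Delta+2$ in $G$. Its blue diameter is at least
$s>2\alpha r$. So the red distance is at most $3\alpha r\le36\alpha^2<2s$.

In both cases the red path avoids $o$. Hence the red path from $x_\Delta$ to
$x_b$ lies in $F$, and its length is at least $L-\Delta>12\alpha s$. This
contradicts the choice of the red tree.
\end{proof}

\section{Concluding Remarks}

Several questions remain.
\begin{itemize}
\item How fast does the stretch of $d$ trees on $X_N^d$ grow? For $d\le2$ the
  growth is polynomial in $N$ \cite{CTX1}, and we expect the same for all $d$.
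\item Which closed $d$-dimensional Riemannian manifolds need $d+1$ trees? In
  particular, does the sphere?
\item Do three spanning trees give constant stretch for all graphs of bounded
  treewidth, or for all planar graphs? By Theorem~\ref{thm:tw}, fewer than three
  do not.
\item The stretch in Corollary~\ref{cor:main} grows rapidly with $D$. Can $O(D)$
  spanning trees achieve stretch polynomial in $D$?
\end{itemize}

\begin{thebibliography}{99}

\bibitem{BFN}
{\sc Y.~Bartal, O.~N. Fandina, and O.~Neiman}, {\em Covering metric spaces by few
trees}, J. Comput. System Sci., 130 (2022), pp.~26--42.

\bibitem{CCLST}
{\sc H.-C. Chang, J.~Conroy, H.~Le, S.~Solomon, and C.~Than}, {\em Light tree
covers, routing, and path-reporting oracles via spanning tree covers in doubling
graphs}, arXiv:2503.22669.

\bibitem{CTX1}
{\sc Y.~Chen, Z.~Tan, and H.~Xu}, {\em Lower bounds on tree covers}, in Proc.
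17th Innovations in Theoretical Computer Science Conference (ITCS), 2026.

\bibitem{CTX2}
{\sc Y.~Chen, Z.~Tan, and H.~Xu}, {\em Euclidean tree covers: sparse cover and
Assouad--Nagata dimension}, arXiv:2612.50895.

\bibitem{CK}
{\sc B.~Chervonenkis and A.~Kupavskii}, {\em The minimum size of a Euclidean tree
cover}, arXiv:2612.47602.

\bibitem{CDKX}
{\sc D.~G. Corneil, F.~F. Dragan, E.~K\"ohler, and Y.~Xiang}, {\em Lower bounds
on collective additive spanners}, arXiv:2504.18508.

\bibitem{DYL}
{\sc F.~F. Dragan, C.~Yan, and I.~Lomonosov}, {\em Collective tree spanners of
graphs}, SIAM J. Discrete Math., 20 (2006), pp.~241--260.

\bibitem{Eng}
{\sc R.~Engelking}, {\em Dimension Theory}, North-Holland, 1978.

\bibitem{Gale}
{\sc D.~Gale}, {\em The game of Hex and the Brouwer fixed-point theorem}, Amer.
Math. Monthly, 86 (1979), pp.~818--827.

\bibitem{GKR}
{\sc A.~Gupta, A.~Kumar, and R.~Rastogi}, {\em Traveling with a Pez dispenser
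(or, routing issues in MPLS)}, SIAM J. Comput., 34 (2005), pp.~453--474.

\bibitem{LPTT}
{\sc H.~Le, H.~Pham, C.~Than, and T.~Tran}, {\em Three trees suffice for a
constant stretch in minor-free graphs}, arXiv:2608.13508. Also circulated as
{\em Covering planar and minor-free graphs: three trees are both necessary and
sufficient for a constant stretch}.

\bibitem{LR}
{\sc E.~Le Donne and T.~Rajala}, {\em Assouad dimension, Nagata dimension, and
uniformly close metric tangents}, Indiana Univ. Math. J., 64 (2015), pp.~21--54.

\bibitem{Liu}
{\sc C.-H. Liu}, {\em Assouad--Nagata dimension of minor-closed metrics}, Proc.
London Math. Soc., 130 (2025).

\end{thebibliography}
\end{document}
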